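# Uniqueness for Maxwell's equations on smooth Riemannian manifolds from one boundary patch at one frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Electromagnetic measurements at one frequency, on an arbitrary open part of the boundary, determine a smooth anisotropic medium with scalar wave impedance up to a diffeomorphism. The manifold is unknown, and no geometric condition is imposed. The proof rests on a continuation theorem for elliptic systems with differential constraints. The same theorem solves the local data problem of smooth isotropic elasticity and the smooth linearized Calderón problem in all dimensions $n\ge3$.

## 1. Results

Let $(M,g)$ be a compact connected oriented smooth Riemannian 3-manifold with boundary, and let $\iota:\partial M\to M$ be the inclusion. Let $\mu>0$ and $\varepsilon$ be smooth, with $\varepsilon$ complex and $\operatorname{Re}\varepsilon>0$. At frequency $\omega>0$, Maxwell's equations for 1-forms $E,H$ are
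$$\mathrm dE=i\omega\mu*_gH,\qquad \mathrm dH=-i\omega\varepsilon*_gE .$$
We assume that $\omega$ is nonresonant: the only solution with $\iota^*E=0$ is zero. For a nonempty open $\Gamma\subset\partial M$, the local admittance map is
$$\Lambda^\Gamma:\ \iota^*E\in C_c^\infty(\Gamma;T^*\Gamma)\longmapsto \iota^*H|_\Gamma .$$

**Theorem 1.** *Let $(M_j,g_j,\varepsilon_j,\mu_j)$, $j=1,2$, be two such media whose oriented boundaries share a patch $\Gamma$. If $\Lambda_1^\Gamma=\Lambda_2^\Gamma$ at one frequency, there is an orientation-preserving diffeomorphism $\Phi:M_2\to M_1$ with*
$$\Phi|_\Gamma=\mathrm{id},\qquad \Phi^*(\mu_1^2g_1)=\mu_2^2g_2,\qquad \Phi^*(\varepsilon_1/\mu_1)=\varepsilon_2/\mu_2 .$$
*In particular, on a smooth bounded Euclidean domain, $\Lambda^\Gamma$ determines scalar $\varepsilon$ and $\mu$.*

The equations depend only on $\mu^2g$ and $\varepsilon/\mu$, so nothing more can be determined. We do not treat permittivity and permeability tensors that are not proportional.

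**Theorem 2.** *Let $M\subset\mathbb R^n$, $n\ge3$, be the closure of a smooth bounded connected domain. Smooth Lamé parameters with $\mu>0$ and $n\lambda+2\mu>0$ are determined by the static displacement-to-traction map, with displacements supported in, and tractions measured on, any nonempty open $\Gamma\subset\partial M$.*

**Theorem 3.** *Let $(M,g)$ be a compact connected smooth Riemannian manifold with boundary, of dimension $n\ge3$, and let $\Gamma\subset\partial M$ be nonempty and open. Let $q$ be smooth, with $0$ not a Dirichlet eigenvalue of $-\Delta_g+q$. If $F\in C^\infty(M)$ and $\int_MFuv\,\mathrm dV=0$ for all solutions $u,v$ with boundary values in $C_c^\infty(\Gamma)$, then $F=0$.*

### Previous results

*Maxwell's equations.* Ola, Päivärinta and Somersalo [1] proved uniqueness for isotropic Euclidean media with full data. Kenig, Salo and Uhlmann [2] recovered $\varepsilon,\mu$ on a known admissible manifold. The partial data theorems require a planar or spherical inaccessible boundary [3], boundary sets adapted to a limiting Carleman weight [4], or coefficients known near the boundary [5]. Unknown metrics were treated with time-domain data [6] and in the real-analytic class [7]. A related problem for forms was solved for analytic metrics and metrics with harmonic curvature [8]. Theorem 1 removes these restrictions. To my knowledge it is new even when $\Gamma=\partial M$, and its isotropic Euclidean case is new for general $\Gamma$.

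*Elasticity.* Full data uniqueness in dimension three was obtained in 2026 by OpenAI [9] and by Diao and Durdiev [10]; see [11] for positive frequency. Partial data results for $n\ge3$ assume special structure, such as constant shear modulus [12], or symmetry or separability [13].

*Products of solutions.* Theorem 3 was known for the Euclidean Laplacian [14]. Busch, Liimatainen and Uhlmann [15] proved it for analytic backgrounds, where they allow $F\in L^\infty$.

*The Calderón problem.* OpenAI's preprints [16] recover a smooth metric, and also a rank-two unitary connection, from one patch at zero frequency. Chen, Jiang, Liu and Tao [17] recover a scalar potential on a known smooth manifold. These results concern equations without constraints. Maxwell fields and elastic fields solve Laplace-type systems, but they form proper subspaces of the solution spaces. The physical data therefore do not directly give the Dirichlet-to-Neumann maps of those systems.

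### Method

The key idea comes from [17]. One continues a mixed Green kernel, which solves the first equation in $x$ and the second in $y$, towards the diagonal. It then transfers solutions of one equation to the other through shrinking spheres. Section 3 adapts the continuation lemmas of [17], with proofs. The global matching follows the Poisson embedding method [18].

Two further ingredients handle systems with constraints and unknown principal part. A Morawetz-type estimate for $\Delta_x-\Delta_y$ in a negatively curved conformal metric replaces the spherical harmonic estimate of [17] and gives polynomial kernel bounds. An algebraic argument on jets then turns any polynomial bound into a quadratic improvement of the difference between the two systems.

## 2. The local theorem

Let $n\ge3$. A *system* is the sheaf $\mathcal S$ of $\mathbb C^m$-valued solutions of finitely many linear differential equations with smooth coefficients, one of which is
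$$Lu=g^{ij}\partial_i\partial_ju+B^i\partial_iu+Cu=0 .$$
Here $g$ is a Riemannian metric and $B^i,C$ are matrices.

Let $J^k_y$ be the space of $k$-jets at $y$ of germs of $\mathcal S$, and let $\mathfrak g_k(y)=\ker(J_y^k\to J_y^{k-1})$. Its elements are homogeneous $g(y)$-harmonic polynomials. The graded ring
$$\mathcal R=\mathbb C[\xi]/(g^{ij}(y)\xi_i\xi_j)$$
is an integrally closed domain because $n\geq3$. Its part $\mathcal R_k$ is dual to the space $\mathcal H_k$ of scalar homogeneous harmonic polynomials of degree $k$.

Call $\mathcal S$ *regular* if:

- $\mathfrak g_0=\mathbb C^m$, $\dim\mathfrak g_k(y)$ is independent of $y$, and $\partial_i\mathfrak g_{k+1}\subset\mathfrak g_k$;
- the $\mathcal R$-module $\mathfrak M=\bigoplus_k\mathfrak g_k^*$, on which $\xi_i$ acts as the transpose of $\partial_i$, is torsion-free.

The $m$ coordinate functionals on $\mathfrak g_0$ generate $\mathfrak M$. We denote this tuple by $\mathbf 1\in\mathfrak M_0^m$.

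**Theorem 4.** *Let $\mathcal S_1,\mathcal S_2$ be systems on a neighbourhood $\Omega$ of $o$, with $\mathcal S_1$ regular. Let the open set $W\subset\Omega$ contain a ball having $o$ on its boundary. Assume:*

1. *$\mathcal S_1=\mathcal S_2$ and $g_1=g_2$ on $W$.*
2. *Off the diagonal there are smooth $m\times m$ kernels $G_j(x,y)$ whose columns lie in $\mathcal S_j$ in $x$ and whose rows lie in $\mathcal S_j$ in $y$. They agree on $W\times W$, and $|G_j|\le C|x-y|^{-a}$ for some positive integer $a$.*
3. *A second-order differential operator $Q$ annihilates $\mathcal S_1$. For $O\subset\Omega$ open, $u\in\mathcal S_1(O)$ and $\varphi,\chi\in C_c^\infty(O)$, with $\chi=1$ near $y$,*
$$\int u^TQ\varphi\,\mathrm dx=0,\qquad u(y)=\int G_1(x,y)^TQ(\chi u)(x)\,\mathrm dx .$$
4. *Call $(u_1,u_2)\in\mathcal S_1(\Omega)\times\mathcal S_2(\Omega)$ a pair if $u_1=u_2$ on $W$. The first members of pairs realize all finite jets of $\mathcal S_1$ at $o$.*

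*Then near $o$ there are a diffeomorphism $\Psi$ and a smooth invertible matrix $\Theta$, both the identity on $W$, such that $\Psi^*g_1$ is conformal to $g_2$ and $u_2=\Theta\,(u_1\circ\Psi)$ for every pair.*

We use interior elliptic estimates and the classical Carleman estimate [19, Chapter VIII]. Call $\theta$ a *strict weight* if $\mathrm d\theta\ne0$ and $\operatorname{Hess}_g\theta$ has positive trace on every 2-plane containing $\nabla\theta$. This condition is conformally invariant. For a strict weight, large $\tau$, and $u$ supported in a fixed compact set,
$$\tau^3\|e^{\tau\theta}u\|^2+\tau\|e^{\tau\theta}\nabla u\|^2\le C\|e^{\tau\theta}Lu\|^2. \tag{1}$$
Matrix lower-order terms are absorbed, and the constants are stable under small smooth perturbations of $L$.

Estimate (1) gives unique continuation from open sets. For metrics near the Euclidean one, the weight $|x-z|^{-1}$ gives the three-ball inequality for concentric balls,
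$$\|u\|_{B_{b+c}}\le C\|u\|_{B_b}^\gamma\|u\|_{B_{3b}}^{1-\gamma},\qquad 0<c\le b/2. \tag{2}$$
Here $\gamma\in(0,1)$ depends only on $c/b$, and $\gamma\to1$ as $c/b\to0$. Norms $\|\cdot\|$ are $L^2$ norms.

## 3. Continuation of product solutions

A *product solution* is a matrix $K(x,y)$ with columns in $\mathcal S_1$ in $x$ and rows in $\mathcal S_2$ in $y$. It solves $(L_1^x+L_2^y)K=0$, so interior estimates and unique continuation apply to it.

**Lemma 5.** *Let $\emptyset\ne S_i\subset O_i\Subset D_i$ be open, with $D_i$ bounded and connected. Suppose all $u\in\mathcal S_i(D_i)$ satisfy*
$$\|u\|_{O_i}\le C\|u\|_{S_i}^{\gamma_i}\|u\|_{D_i}^{1-\gamma_i},\qquad\gamma_1+\gamma_2>1. \tag{3}$$
*Let $K$ be a bounded product solution on $(D_1\times S_2)\cup(S_1\times D_2)$. There is a product solution on $O_1\times O_2$, equal to $K$ on the overlap, with norm at most $C'\sup|K|$.*

*Proof.* Normalize $\sup|K|=1$. Restriction from $\mathcal S_1(D_1)\cap L^2$ to $L^2(S_1)$ is compact and injective. Choose an orthonormal basis $w_k$ whose restrictions are orthogonal, with decreasing norms $\sigma_k$. By interior estimates the restriction factors through every Sobolev space on a cube. Thus $\sigma_k=O(k^{-N})$ for every $N$.

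Put $b_k(y)=\sigma_k^{-2}\int_{S_1}w_k(x)^*K(x,y)\,\mathrm dx$. This row lies in $\mathcal S_2(D_2)$, and $\|b_k\|_{D_2}\lesssim\sigma_k^{-1}$. For $y\in S_2$ it is the coefficient of $w_k$ in $K(\cdot,y)$, so $\|b_k\|_{S_2}\lesssim1$. By (3),
$$\|w_kb_k\|_{O_1\times O_2}\lesssim\sigma_k^{\gamma_1+\gamma_2-1}.$$
Hence $\sum w_kb_k$ converges to a product solution, equal to $K$ on $O_1\times S_2$.

If $z\in L^2(S_1)$ is orthogonal to all $w_k$, then $\int_{S_1}z^*K\,\mathrm dx$ vanishes on $S_2$, and hence on $D_2$. So the sum also equals $K$ on $S_1\times O_2$. ∎

Call $\rho(x,y)$ *pseudoconvex* at $z_0=(x_0,y_0)$ if there are strict weights $\theta_i$ for $g_i$, vanishing at $x_0$ and $y_0$ respectively, such that near $z_0$
$$\rho-\rho(z_0)\ge\theta_1(x)+\theta_2(y)+c(|x-x_0|^2+|y-y_0|^2),\qquad c>0. \tag{4}$$
Here is a sufficient condition. Use any metrics conformal to $g_1,g_2$, and suppose $\nabla_x\rho,\nabla_y\rho\neq0$. Let $Z^\perp$ be the part of $Z$ orthogonal to $(\nabla_x\rho,0)$ and $(0,\nabla_y\rho)$. It suffices that at $z_0$, for some $\kappa>0$,
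$$\operatorname{Hess}\rho(Z,Z)\ge\kappa\big(|Z^\perp|^2-\tfrac1{10}|Z|^2\big). \tag{5}$$
Indeed, give $\theta_i$ the corresponding partial gradient of $\rho$ and the Hessian $\kappa(|Z_i^\perp|^2-\frac14|Z_i|^2)$.

**Lemma 6.** *If $\rho$ is pseudoconvex at $z_0$, a product solution on $\{\rho>\rho(z_0)\}$ near $z_0$ extends to a neighbourhood of $z_0$.*

*Proof.* In each factor use centred coordinates $(x',s)$ with $s=\theta_i$. For small $\kappa>0$, the function $\phi(s)=s-\kappa s^2$ is still a strict weight. Choose successively $b$ small, $\ell\ll b^2$ and $e\ll\kappa\ell^2$. Set
$$D_i=\{|x'|<b,\ -\ell<s<2\ell\},\qquad D_i'=\{|x'|<\tfrac34b,\ -\ell+e<s<\ell+3e\},$$
$$S_i=D_i'\cap\{s>\ell\text{ or }|x'|>b/2\},\qquad O_i=S_i\cup(D_i'\cap\{s>-e\}).$$
By (4), the closures of $D_1\times S_2$ and $S_1\times D_2$ lie in $\{\rho>\rho(z_0)\}$.

Take a cutoff in $C_c^\infty(D_i')$ equal to one on $\{|x'|\le\frac23b,\ -\ell+2e\le s\le\ell+2e\}$. Apply (1) with weight $\phi$, bound the commutator by interior estimates, and optimize in $\tau$. This gives (3) with
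$$\gamma_i=\frac{\phi(-e)-\phi(-\ell+2e)}{\phi(\ell+3e)-\phi(-\ell+2e)}>\frac12,$$
since the quotient equals $(1+\kappa\ell)/2$ at $e=0$. Lemma 5 gives a solution on $O_1\times O_2$.

From a point near $z_0$ with $\rho>\rho(z_0)$, increase the $s$-coordinate of $y$ until $y\in S_2$. The function $\rho$ increases along this path. Unique continuation along it shows that the new and old solutions agree. ∎

**Lemma 7.** *Let $\rho$ be smooth on an open set $\mathcal O$, and let $\nu$ be a vector field with $\nu\rho=1$. Let $\mathcal A\subset\mathcal O$ be open and invariant under the forward flow within $\mathcal O$. Suppose $\mathcal C=\{\rho\ge c_0\}\setminus\mathcal A$ is compact and $\rho$ is pseudoconvex on $\mathcal C$. Then product solutions on $\mathcal A$ extend to $\mathcal A\cup\{\rho>c_0\}$.*

*Proof.* For $c\ge c_0$, every forward trajectory in $\mathcal A_c=\mathcal A\cup\{\rho>c\}$ reaches $\mathcal A$. So extensions to $\mathcal A_c$ are unique. Since $\mathcal A_c=\mathcal A$ for large $c$, there is a least $c\ge c_0$ admitting an extension.

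If $c>c_0$, cover $\mathcal C\cap\{\rho=c\}$ by finitely many flow boxes on which Lemma 6 gives extensions. Within an intersection of two boxes, or of a box with $\mathcal A_c$, every point flows into $\{\rho>c\}$. The extensions therefore agree by unique continuation. They cover $\mathcal A_{c'}$ for some $c'<c$, a contradiction. ∎

**Families.** Suppose the systems depend on $h$, and the coefficients of $L_i$ converge smoothly on compact sets as $h\to0$. A *bounded family* on an open set consists of product solutions that, near each compact subset, are defined and uniformly bounded for small $h$. Identify families that agree on each compact subset for small $h$. Bounded families can be glued and satisfy unique continuation.

If $\rho$ is pseudoconvex for the limit metrics, the sets and constants in Lemmas 5 and 6 are independent of small $h$, and only data on compact sets are used. Thus Lemma 6 holds for bounded families, and so does Lemma 7, with the same proof.

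## 4. Shrinking the tube

In Sections 4–6 assume the hypotheses of Theorem 4. Choose coordinates with $o=0$, $g_j(0)=I$ and $W\supset B(-ce_n,c)$.

Rescale by a small factor $h$: replace $u(x)$ by $u(hx)$, $g_j(x)$ by $g_j(hx)$ and $G_j(x,y)$ by $G_j(hx,hy)$. The rescaled $L_j$ converge to the Euclidean Laplacian, and $W\supset B(-e_n,1)$. Writing $d=|x-y|$, we have $|\partial^\alpha G_j|\lesssim(hd)^{-a}d^{-|\alpha|}$ on bounded sets. Put
$$s=|y+e_n|,\qquad t=\tfrac12-\tfrac1s,\qquad Y=\{\tfrac12<s<3\}.$$
For a positive nondecreasing continuous function $R$ of $t$, let
$$\mathcal T(R)=\{(x,y):y\in Y,\ R(y)<d<1\}.$$
We say that *$K$ exists outside $R$* if there is a product solution $K$ on $\mathcal T(R)$ equal to $G_1$ for $s<1$. By connectedness such kernels agree on overlaps. The difference $D=K-G_1$ satisfies
$$L_1^xD=0,\qquad L_2^yD=-L_2^yG_1,\qquad D=0\ \text{ for }s<1. \tag{6}$$

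Fix constants $A_k\geq1$, large enough for the universal bounds in Section 6.2. A triple $(r,R,\beta)$ of positive smooth functions of $t\in[-2,\frac14]$, with $R$ nondecreasing and $\beta\ge1$, is *admissible* if:

- $(\log r)'\ge12$ and $(\log r)''\le0$;
- for $k\ge1$, the $k$th derivatives of $\log r$, $\log R$ and $\log\beta$ are bounded by $A_k\beta^k$;
- $R\beta^5\le\epsilon_0$, and $r\ge10R$ for $t\ge\frac1{10}$;
- $|\partial^\alpha(g_1-g_2)|\le r^3$ on $Y$ for $|\alpha|\le4$.

Unless indicated otherwise, these functions are evaluated at $y$.

**Proposition 8.** *There are $\epsilon_0>0$, $N_1\in\mathbb N$ and $C$ with the following property for all small $h$ and all admissible triples. If $K$ exists outside $R/4$, then it exists outside $4r$, and $|D|\le Cr^{-n}\mathcal B$ on $\mathcal T(4r)$, where*
$$\mathcal B=\sup_{\mathcal T(R/4)}r^{-N_1}|D|+\sup_{\mathcal T(r/2)}r^{-N_1}|L_2^yG_1| .$$

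*Proof.* **Step 1: geometry.** Let $\hat g_i=r^{-2}g_i$ and $F=\log r$. On a 2-plane $\Pi$,
$$\sec_{\hat g_1}=r^2\big(\sec_{g_1}+\operatorname{tr}_\Pi\operatorname{Hess}F-|\mathrm dF|_{\Pi^\perp}|^2\big).$$
Let $v\in[0,1]$ be the squared length of the $\Pi^\perp$-component of the radial unit vector. In the Euclidean metric, for $s\le4$,
$$\operatorname{tr}_\Pi\operatorname{Hess}t-12|\mathrm dt|_{\Pi^\perp}|^2=-s^{-3}\big(1+v(12/s-3)\big)\le-s^{-3}.$$
Since $F'\ge12$ and $F''\le0$, it follows that $\sec_{\hat g_1}\le-cr^2$ for small $h$.

On $\mathcal O=\{y\in Y,\ 0<d<5R\}$, let $\rho$ be the length of the short $\hat g_1$-geodesic from $y$ to $x$. The functions $r,R,\beta$ vary by factors $1+O(d\beta)$ on $B(y,10d)$. So $\rho r/d$ is as close to $1$ as we wish, for small $\epsilon_0$ and $h$. With respect to $\hat g_1\oplus\hat g_1$, we claim
$$|\nabla_x\rho|=|\nabla_y\rho|=1,\qquad|\nabla^k\rho|\lesssim\rho^{1-k},\qquad\operatorname{Hess}\rho(Z,Z)\gtrsim r^2\rho|Z^\perp|^2, \tag{7}$$
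$$|\nabla^k(\Delta_x\rho-\Delta_y\rho)|\lesssim r^2\rho^{1-k}\qquad(k\le2). \tag{8}$$

To prove these at a given point, dilate $B(y,10d)$ to radius $10$ and multiply the metric by the constant $(r/d)^2$. The new metric is close to Euclidean, with derivatives of order $k$ of size $O((d\beta)^k)$. Hence
$$\mathrm{Rm}=O((d\beta)^2),\qquad\nabla\mathrm{Rm}=O((d\beta)^3),\qquad\sec\le-cd^2 .$$
The derivatives of the distance are bounded at separations near $1$. Its Hessian is the index form of the normal Jacobi field $J$ with end values $Z^\perp$. This is at least $\int(|J'|^2+cd^2|J|^2)\gtrsim d^2|Z^\perp|^2$. Scaling back gives (7).

In the normalized metric, the Riccati equation along the geodesic $\gamma$ gives
$$\Delta_x\rho=\frac{n-1}\rho-\frac1{\rho^2}\int_0^\rho\sigma^2\operatorname{Ric}(\gamma',\gamma')\,\mathrm d\sigma+O((d\beta)^4).$$
Replacing the Ricci term by its midpoint value costs $O((d\beta)^3)$ and makes this expression symmetric in the endpoints. Thus $\Delta_x\rho-\Delta_y\rho=O((d\beta)^3)$ on a neighbourhood of fixed size. Its derivatives are bounded, so by interpolation its $C^2$ norm is $O((d\beta)^{5/2})$. This is $O(d^2)$ because $d\beta^5\lesssim1$. Scaling back gives (8).

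**Step 2: existence.** Where $\rho\ge\frac12$ we have $r\lesssim\epsilon_0$. Replacing $\hat g_1$ by $\hat g_2$ in the second factor changes the metric by $O(r^3)$ and $\operatorname{Hess}\rho$ by $O(r^3/\rho)$. So (7) implies (5).

Apply Lemma 7 with $c_0=\frac12$ and $\mathcal A=\mathcal O\cap\{s<1\text{ or }d>R/4\}$, taking $K=G_1$ for $s<1$. Let $\nu$ move $x$ radially away from the fixed point $y$. The set $\mathcal C$ is compact, since on it $s\ge1$, $t\le\frac1{10}$ and $r/3\le d\le R/4$. Thus $K$ extends to $\{\rho>\frac12\}$.

**Step 3: a weighted inequality.** Let $u$ be smooth, with compact support in $\mathcal O\cap\{\rho\ge1\}$. It need not vanish at $\rho=1$. We show that for a large fixed $N$,
$$\int_{\rho>1}(\rho-1)^{2N}d^{-2}|u|^2\,\mathrm dx\,\mathrm dy\lesssim\int_{\rho>1}(\rho-1)^{2N}\big(|L_1^xu|^2+|L_2^yu|^2\big)\,\mathrm dx\,\mathrm dy. \tag{9}$$
Until $N$ is fixed, constants are independent of it. Integrals are over $\{\rho>1\}$, with the volume of $\hat g_1\oplus\hat g_1$. Put
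$$f=N\log(\rho-1),\qquad \mathsf m=r^2\rho f'e^{2f}\ge Nr^2e^{2f}.$$
The weight kills all boundary terms. Write $\Delta_1=\Delta^x_{\hat g_1}$ and $\Delta_2=\Delta^y_{\hat g_2}$. Define
$$\mathsf G=\hat g_1^{-1}\oplus\big(-|\mathrm d_y\rho|_{\hat g_2}^{-2}\,\hat g_2^{-1}\big),\quad \mathsf P=\operatorname{div}(\mathsf G\,\mathrm d\,\cdot),\quad X=\mathsf G\,\mathrm d\rho,\quad \mathsf A=2X+\mathsf P\rho .$$
The normalization gives $\mathsf G(\mathrm d\rho,\mathrm d\rho)=0$. Consequently $e^f\mathsf Pe^{-f}=\mathsf P-f'\mathsf A$.

Let $w$ be real and scalar, supported as above, and put $v=e^fw$. Let $\operatorname{Hess}^{\mathsf G}$ denote the Hessian of the indefinite metric $\mathsf G^{-1}$. Integration by parts gives
$$-2\int\mathsf Pv\,f'\mathsf Av=\int4\operatorname{Hess}^{\mathsf G}f(\mathsf G\mathrm dv,\mathsf G\mathrm dv)-(\mathsf P^2f)v^2 .$$
Since $X\rho=0$, we have $\operatorname{Hess}^{\mathsf G}\rho(X,\cdot)=0$ and
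$$\mathsf P^2f=f'\mathsf P^2\rho+f''\big(2X\mathsf P\rho+(\mathsf P\rho)^2\big),$$
$$\int f''(\mathsf Av)^2=\int f''\Big(4(Xv)^2-\big(2X\mathsf P\rho+(\mathsf P\rho)^2\big)v^2\Big).$$
Together these yield
$$\int e^{2f}(\mathsf Pw)^2=\int(\mathsf Pv)^2+(f'^2+f'')(\mathsf Av)^2+f'e^{2f}\big[4\operatorname{Hess}^{\mathsf G}\rho(\mathsf G\mathrm dw,\mathsf G\mathrm dw)-(\mathsf P^2\rho)w^2\big].$$
Here $f'^2+f''\ge0$. The tensor $\mathsf G$ differs from $\hat g_1^{-1}\oplus(-\hat g_1^{-1})$ by a term whose $k$th derivatives are $O(r^3\rho^{-k})$ for $k\le4$. So (7) and (8) give
$$\int\mathsf m|\nabla^\perp w|^2\lesssim I+\int\mathsf m\big(\rho^{-2}w^2+r|\nabla w|^2\big),\qquad I=\int e^{2f}\big(|\Delta_1w|^2+|\Delta_2w|^2\big). \tag{10}$$

To control radial derivatives, fix $y$ and set $Z=r(y)^2\rho e^{2f}\nabla_x\rho$. Rellich's identity is
$$-2\int\Delta_1w\,Zw=\int2\nabla Z(\nabla_xw,\nabla_xw)-\operatorname{div}Z\,|\nabla_xw|^2 .$$
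The right integrand equals $2\mathsf m(|\nabla_xw|^2-2|\nabla_x^\perp w|^2)+O(\mathsf m/N)|\nabla_xw|^2$. Also $|Z|^2/\mathsf m\lesssim e^{2f}$. The same computation in $y$, using $\hat g_2$ and $r(x)$, has an additional error $O(r^3)\mathsf m|\nabla w|^2$. Hence
$$\int\mathsf m|\nabla w|^2\lesssim I+\int\mathsf m|\nabla^\perp w|^2. \tag{11}$$

Next, $\operatorname{div}(\rho^{-2}Z)\ge\mathsf m\rho^{-2}$ and $|\rho^{-2}Z|\le\mathsf m/(N\rho)$. Integrating $\operatorname{div}(w^2\rho^{-2}Z)$ gives
$$\int\mathsf m\rho^{-2}w^2\le4N^{-2}\int\mathsf m|\nabla w|^2. \tag{12}$$
For large $N$ and small $\epsilon_0$, (10)–(12) imply
$$N\int r^2e^{2f}\big(|\nabla w|^2+\rho^{-2}w^2\big)\lesssim I. \tag{13}$$

Apply (13) to the real and imaginary parts of the entries of $w=(r(x)r(y))^{(n-2)/2}u$. We have
$$\Delta_{\hat g_i}(r^{(n-2)/2}u)=r^{(n+2)/2}\big(\Delta_{g_i}u+O(\beta^2)u\big),\qquad\beta^2\lesssim1/d .$$
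Therefore $|\Delta_iw|\lesssim r^n|L_iu|+r(|\nabla w|+|w|/\rho)$. Fix $N=N_1$ large enough to absorb the last two terms in (13). The volume is comparable to $r^{-2n}\mathrm dx\,\mathrm dy$, so (9) follows.

**Step 4: the bound.** Apply (9) to $u=\chi(d/R)D$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The support condition holds because $D=0$ for $s<1$ and $r\ge10R$ for $t\ge\frac1{10}$.

On the support, $\rho\lesssim R/r$. By (6) and interior estimates, $|L_iu|\lesssim R^{-2}r^{N_1}\mathcal B$. Thus $\|D\|_{\{\rho\ge2,\ d\le R\}}\lesssim\mathcal B$.

Interior estimates on balls of radius $r/10$ in $\mathbb R^{2n}$ now give $|D|\lesssim r^{-n}\mathcal B$ for $4r<d\le R/2$. On the rest of $\mathcal T(4r)$ this follows from the definition of $\mathcal B$. ∎

## 5. Starting the continuation

**Lemma 9.** *Fix $\delta>0$. For small $h$ there is a product solution on $\{|y|<5,\ \delta<d<1\}$, equal to $G_1$ for $s<1$ and bounded by $C_\delta h^{-a}$.*

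*Proof.* Translate the coordinates so that $o=10e_n$. Take $h^aG_1$ where $y_n<10$ and $h^aG_2$ where $x_n<10$. This defines a bounded family off the diagonal. Give $\mathbb H=\{x_n>0\}$ its hyperbolic distance $d_{\mathbb H}$.

We first record a construction. Let $D,D'$ be bounded domains with disjoint closures, both meeting $\{x_n<0\}$. Let $C\subset D$ and $C'\subset D'\cap\{x_n\le0\}$ be compact. Choose an open $O$ with $C\subset O\Subset D$ that meets $\{x_n<0\}$. Chaining (2) gives interpolation from $O\cap\{x_n<0\}$ to $O$, with some exponent $\gamma>0$.

Cover $C'$ by finitely many balls $B(z,b+c)$ with $B(z,b)\subset\{x_n<0\}$ and $B(z,3b)\Subset D'$. Call their union $O'$. For small $c/b$ the exponent in (2) exceeds $1-\gamma$. Lemma 5 then continues the family to $O\times O'$ and to $O'\times O$, in agreement with $h^aG_2$ for $x_n<0$. The exponents are unchanged by dilations and horizontal translations.

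Apply this first with $x\in C=\{2\le|x|\le4\}$ and $y\in C'=\{0\}$, and with all large dilates. Overlapping shells have connected intersections that meet $\{x_n<0\}$. We obtain a family on $\{|x|>A\}\times B(0,3)$ for some $A>3$.

Apply it next with $x\in C'=\{|x|\le2A,\ x_n\le0\}$ and $y\in C=\{e_n\}$. Take $D'=\{|x|<3A,\ x_n<\frac12\}$, and let $D$ be a thin tube from $e_n$ to the lower half-space that avoids $\overline{D'}$. This gives a family for $|x|<2A$, $x_n<c'$ and $y$ near $e_n$.

The two families agree on their connected overlap. Thus, for $y$ near $e_n$, we have covered all $x$ outside a compact subset of $\mathbb H$. Move $e_n$ to any point of $\mathbb H$ by a similarity and glue by unique continuation in $x$. For some $\rho_0$, we obtain a family for all $y\in\mathbb H$ and all $x\in\mathbb R^n$ outside $\overline{B_{\mathbb H}(y,\rho_0)}$.

Now fix $c_0>0$ and put
$$\rho=d_{\mathbb H}(x,y)-\kappa\log\cosh d_{\mathbb H}(y,e_n),\qquad\mathcal A=\{d_{\mathbb H}(x,y)>\rho_0\}.$$
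The function $\log\cosh d_{\mathbb H}(\cdot,e_n)$ is proper, with bounded gradient and Hessian. So $\{\rho\ge c_0\}\setminus\mathcal A$ is compact. The index form gives $\operatorname{Hess}d_{\mathbb H}\gtrsim|Z^\perp|^2$ on $\{c_0\le d_{\mathbb H}\le\rho_0\}$. Hence (5) holds for small $\kappa>0$.

Lemma 7, with the hyperbolic radial field in $x$, continues the family to $\{\rho>c_0\}$. For small $c_0$ and $\kappa$ this contains the closure of the required set. Agreement with $h^aG_1$ for $y$ in the known ball follows by unique continuation from $x_n<0$. ∎

**Lemma 10.** *There is an integer $N_2$ with the following property. For every integer $p\ge1$ there are arbitrarily small $h$ such that, with $\eta=h^p$, the kernel $K$ exists outside $\eta^5$ and $|K|+|G_1|\le\eta^{-N_2}$ on $\mathcal T(\eta^5)$.*

*Proof.* Suppose that at scale $h$ we have $K$ on $\{|y|<5,\ \delta<d<1\}$, with $|K|\le A$. Take
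$$R=4\delta,\qquad\beta=10\log(1/\delta),\qquad r=40\,\delta^{1-10t}.$$
On $Y$ we have $r\ge\delta^{16}$. The triple is therefore admissible if $\delta$ is below a fixed constant and $\|g_1-g_2\|_{C^4(Y)}\le\delta^{48}$.

For $|y|<\frac14$ we have $t<-\frac3{10}$, so $4r\le\delta^2/20$. Apply Proposition 8 and rescale by $20$. We recover the initial situation, with $(h,\delta,A)$ replaced by
$$\big(h/20,\ \delta^2,\ \delta^{-C}(A+h^{-a})\big),$$
where $C$ is fixed.

Start from Lemma 9 with a fixed small $\delta_0$ and a small $h_0$. Stop at the first $i$ with $\delta_i=\delta_0^{2^i}\le h_0^{10p}$. Since $g_1-g_2$ vanishes to infinite order at $o$, all steps are admissible when $h_0$ is small.

We have $i=O(\log\log(1/h_0))$, so the final scale satisfies $h_0^2\le h\le h_0$. Thus $\eta^{20}\le\delta_i\le\eta^5$. Finally $\prod_{k<i}\delta_k^{-1}\le\delta_i^{-1}$, which gives the bound with $N_2$ independent of $p$. ∎

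## 6. Proof of Theorem 4

### 6.1 Normalization

Choose $m$ pairs whose values at $o$ are the standard basis. Use their $j$th members as a frame for $\mathcal S_j$. These pairs become the constant basis vectors.

Torsion-freeness and hypothesis 4 give $n$ further pairs that vanish at $o$ and whose first components $z_j^i$ satisfy $\mathrm dz_j^i(o)=\mathrm dx^i$. Use $\operatorname{Re}z_j^i$ as coordinates for $\mathcal S_j$.

The two changes of frame and coordinates agree on $W$ and preserve the hypotheses. Multiply $L_2$ by a positive function, equal to $1$ on $W$, so that
$$\dot g=g_2^{-1}-g_1^{-1}$$
is $g_1$-tracefree. It now suffices to prove that near $o$ we have $\dot g=0$ and $u_1=u_2$ for all pairs.

Apply Sections 4 and 5 to the normalized systems, and fix
$$N=n+N_2+5N_1+2a+1,\quad l_0=5(N+N_1+2a),\quad M=2l_0+2a+N_1+6,\quad k=2M+N .$$
Enlarge our list of pairs to a finite list whose first members span $J_y^{k+2}$ for $y$ near $o$. Let $U_j$ be the matrix whose columns are the $j$th members, and put $V=U_2-U_1$. This is a fixed smooth function vanishing on $W$.

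### 6.2 The induction

A large integer $p\ge12$ is fixed in Section 6.3, independently of $h$. Then $h$ is chosen small, as in Lemma 10, and $\eta=h^p$. Implied constants are independent of $h$ and of the induction index $j$. Define
$$Z_j(t)=2\sum_{i=1}^je^{-it},\qquad r_j=\eta Z_j^{-p},\qquad R_j=\eta^2Z_j^{-p/2},\qquad\beta_j=pZ_j .$$
On $[-2,\frac14]$, the function $\log Z_j$ is convex with derivative at most $-1$. Moreover,
$$1\le Z_j\le Z_{j+1}\le9Z_j,\qquad|Z_j^{(i)}|\le C_iZ_j^{i+1}.$$
For the last bound, if $t\le1/j$ use $Z_j\gtrsim j$. If $t\ge1/j$, use $Z_j\gtrsim1/t$ and $|Z_j^{(i)}|\lesssim t^{-i-1}$. Also $Z_j\le20$ for $t\ge\frac1{10}$. So for small $h$ the first three admissibility conditions hold, with constants $A_k$ independent of $p$ and $j$.

We prove for every $j$:
$$K\text{ exists outside }4r_j,\qquad|K|\le r_j^{-N}\text{ on }\mathcal T(4r_j),\qquad|V|\le r_j^M\text{ on }Y. \tag{$*_j$}$$
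For $j=1$ this follows from Lemma 10 and the infinite-order vanishing of $V$ at $o$.

Assume $(*_j)$, and write $r=r_j$. For $u\in\mathcal S_1$ on $\{d<7r\}$, define
$$T_yu=\int K(x,y)^TQ(\chi u)(x)\,\mathrm dx .$$
Here $\chi=1$ for $d\le5r$ and $\chi=0$ for $d\ge6r$. The operator and the integral are taken in the unscaled coordinates.

By hypothesis 3, $T_yu$ does not change when $\chi$ is altered inside the annulus where $K$ is defined. We may thus keep $\chi$ fixed as $y$ varies locally, so $y\mapsto T_yu$ lies in $\mathcal S_2$. For $s<1$ it equals $u(y)$. Unique continuation and interior estimates give
$$T_yU_1=U_2(y),\qquad K(x,y)^T=T_y\big[G_1(x,\cdot)^T\big]\quad(7r<d<1), \tag{14}$$
$$|T_yu|\lesssim r^{-N}\sup_{d<7r}|u| . \tag{15}$$

### 6.3 Quadratic improvement

We prove that
$$|V|\lesssim r^{2M-1}\quad\text{on }Y. \tag{16}$$
In this subsection derivatives are taken in the unscaled coordinates. Call a smooth function near $o$ *fixed* if it is independent of $p,h,j$ and vanishes on $W$. We use two facts.

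**(a)** *If $F$ is fixed and $|F|\lesssim r^b$ on $Y$, then $|\partial^\alpha F|\lesssim r^{b-|\alpha|/p}$ on $Y$.*

This is trivial for $s<1$. For $t\ge\frac1{10}$ it follows from infinite-order vanishing at $o$, since there $r\gtrsim h^p$. Elsewhere, $r$ varies by a bounded factor on a ball in $Y$ of unscaled radius $\sigma=cr^{1/p}=ch/Z_j$. On that ball use
$$|\partial^\alpha F|\lesssim\sigma^{-|\alpha|}\sup|F|+\sigma^{i-|\alpha|}\|F\|_{C^i},\qquad i>\max(bp,|\alpha|).$$

**(b)** *Let $\mathcal D$ be a first-order operator, independent of $p,h,j$, whose symbol at $o$ is injective for every nonzero complex covector. If $F$ is fixed and $|\mathcal DF|\lesssim r^b$, then $|F|\lesssim r^{b-C/p}$, with $C$ depending only on $\mathcal D$.*

This is the standard finite type argument. By the Nullstellensatz and Cramer's rule, for some $i$ every $\zeta^\alpha I$ with $|\alpha|=i$ is a left multiple of the symbol by a homogeneous polynomial matrix. This surjectivity condition persists near $o$. Hence
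$$|\nabla^iF|\lesssim\sum_{i'<i}\big(|\nabla^{i'}F|+|\nabla^{i'}\mathcal DF|\big).$$
Apply (a), and then Gronwall's inequality along radial segments from $s=1$. The function $r$ increases along these segments, which proves (b).

Call a fixed function *negligible* if it is $O(r^{2M-C/p})$ with $C$ independent of $p$. By (a), derivatives of negligible functions are negligible.

Let $\mathcal F_l(y)$ be the span of the rows of $\partial^\alpha U_1(y)$, $|\alpha|\le l$. For $l\le k+2$ these are smooth bundles, and $\mathcal F_l/\mathcal F_{l-1}=\mathfrak M_l$, with $\mathcal F_{-1}=0$. We show by descending induction that $V$ is negligible modulo $\mathcal F_l^m$.

**The starting point $l=k$.** If $U_1c$ has zero $k$-jet at $y$, then (14), (15) and Taylor's formula give $|V(y)c|\lesssim r^{k+1-N}|c|$. Such vectors $c$ form the annihilator of $\mathcal F_k(y)$. This proves the claim for $l=k$.

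**The equation.** Write $L_2=L+\dot g^{ij}\partial_i\partial_j$. Then $L$ has the same principal part as $L_1$. Differentiating $L_1U_1=0$ shows that $L$ maps sections of $\mathcal F_l^m$ to sections of $\mathcal F_{l+1}^m$. It induces a first-order operator
$$\mathcal D_l:\mathfrak M_l^m\to\mathfrak M_{l+1}^m$$
whose symbol at $\zeta$ is multiplication by $2g_1^{ij}\zeta_i\xi_j$. By torsion-freeness this is injective for complex $\zeta\ne0$.

Modulo $\mathcal F_1^m$ we have $L_2V=-L_2U_1\equiv-\dot g(\xi)\mathbf 1$. The map $\dot g\mapsto\dot g(\xi)\mathbf 1$ is injective on tracefree tensors. By $(*_j)$ and (a),
$$|\partial^\alpha\dot g|+|\partial^\alpha L_2U_1|\lesssim r^{M-(2+|\alpha|)/p}. \tag{17}$$
So the product $\dot g^{ij}\partial_i\partial_jV$ is negligible.

Suppose $V-A$ is negligible, where $A$ is the orthogonal projection of $V$ onto $\mathcal F_l^m$. Let $\bar A$ be its class in $\mathfrak M_l^m$. The equation $L_2U_2=0$ shows that
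$$LA+\dot g^{ij}\partial_i\partial_jU_1\quad\text{is negligible modulo }\mathcal F_1^m. \tag{18}$$
We must prove that $\bar A$ is negligible.

**The case $l\ge2$.** By (18), $\mathcal D_l\bar A$ is negligible. Apply (b).

**The case $l=1$.** Now $\mathcal D_1\bar A+\dot g(\xi)\mathbf 1$ is negligible. Write $\bar A=X\mathbf 1+A'$, where $X=X^i\xi_i$ and $A'$ lies in a smooth complement of $\mathcal R_1\mathbf 1$. Also split off $\mathcal R_2\mathbf 1$ from $\mathfrak M_2^m$. We obtain three relations, each with negligible error.

*First*, the equation modulo $\mathcal R_2\mathbf 1$ contains neither $\dot g$ nor derivatives of $X$. Its symbol on $A'$ is injective at complex covectors. Indeed, suppose $\ell A'=b\mathbf 1$ with $0\ne\ell\in\mathcal R_1$ and $b\in\mathcal R_2$. Then $b/\ell$ preserves the finitely generated torsion-free module $\mathfrak M$. It is therefore integral over $\mathcal R$, and so belongs to $\mathcal R_1$. Thus $A'\in\mathcal R_1\mathbf 1$, which forces $A'=0$.

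*Second*, take the imaginary part of the $\mathcal R_2$-component. It contains neither the real tensor $\dot g$ nor derivatives of $\operatorname{Re}X$. Its symbol on $\operatorname{Im}X$ is multiplication by $2g_1^{ij}\zeta_i\xi_j$ from $\mathcal R_1$ to $\mathcal R_2$. This is injective.

*Third*, take the pair defining the $i$th coordinate and subtract constant pairs so that its first member vanishes at $y$. By the normalization, the first component of $V$ on this combination has zero real part. So $\operatorname{Re}(X^\nu\partial_\nu z_1^i)$ is a real-linear function of $A'$, up to a negligible error. Since $\operatorname{Re}z_1^i=x^i$, this expresses $\operatorname{Re}X$ real-linearly in terms of $(A',\operatorname{Im}X)$.

Substitute the third relation into the first two. The result is a real first-order system for $(A',\operatorname{Im}X)$ with block triangular symbol. Both diagonal blocks remain injective after complexification. By (b), $\bar A$ is negligible.

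**The case $l=0$.** Here $A=BU_1$ for an $m\times m$ matrix $B$. The first $m$ columns of $U_1$ form the identity, and those of $V$ vanish. So $B$ is negligible.

After these finitely many steps, $|V|\lesssim r^{2M-C/p}$ with $C$ independent of $p$. Fix $p\ge\max(12,C)$. This proves (16).

### 6.4 Closing the induction

Now let $(r,R,\beta)=(r_{j+1},R_{j+1},\beta_{j+1})$. We have $r_j\lesssim r\le\eta\le h$. For small $h$, (16) gives $|V|\le r^M$, and (17) gives the last admissibility condition.

We check that $K$ exists outside $R/4$, and estimate $\mathcal B$. Put $z=Z_{j+1}^{p/2}$, so that $r=\eta z^{-2}$ and $R=\eta^2z^{-1}$.

*Where $z\le\eta^{-2}$*, we have $r\ge\eta^5$ and $R/4>\eta^5$. Lemma 10 supplies $K$ for $d>R/4$, with $r^{-N_1}|D|\le\eta^{-N_2-5N_1}$.

*Where $z\ge\eta^{-2}$*, we have $r/R\le z^{-1/2}\le r^{1/5}$. So $d>R/4$ implies $d\gg r_j$, and $(*_j)$ supplies $K$. Let $w$ be a column of $G_1(x,\cdot)^T$. Choose $c$ with $|c|\lesssim(hd)^{-a-l_0}$ such that $U_1c$ has the same $l_0$-jet at $y$ as $w$. By (14), the corresponding column of $D^T$ is
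$$T_yw-w(y)=V(y)c+T_y(w-U_1c).$$
Using (15), Taylor's formula and $hd\ge r^2$, we get
$$|D|\lesssim r^{M-2a-2l_0}+r^{-N-2a}(r/d)^{l_0+1}\lesssim r^{N_1}.$$

For the source term, match 2-jets in the same way and use (17). On $\mathcal T(r/2)$,
$$|L_2^yG_1|\lesssim r^{M-1}(hd)^{-a-2}\lesssim r^{N_1}.$$

Thus $\mathcal B\lesssim\eta^{-N_2-5N_1}$. Proposition 8 gives $K$ outside $4r$, with
$$|K|\lesssim r^{-n}\eta^{-N_2-5N_1}+r^{-2a}\lesssim r^{1-N}.$$
For $h$ small, independently of $j$, this proves $(*_{j+1})$.

As $j\to\infty$, $r_j\to0$ on $\{t<0\}$, which contains $o$. Hence $V=0$ near $o$. By (17), $\dot g=0$ and $L_2U_1=0$ there. Since $U_1$ spans the 2-jets, $L_2$ annihilates $\mathcal S_1$ near $o$. Unique continuation for $L_2$ now gives $u_1=u_2$ for every pair. Undoing the normalization proves Theorem 4. ∎

## 7. Proof of Theorem 1

Replace $g$ by $\mu^2g$ and $H$ by $i\omega H$. With $q=\omega^2\varepsilon/\mu$, the equations become
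$$\mathrm dE=*H,\qquad\mathrm dH=q*E. \tag{19}$$
Equivalently, $PE=(\mathrm d^*\mathrm d-q)E=0$ and $(E,H)=\mathcal JE:=(E,*\mathrm dE)$. We must recover $(M,g,q)$.

We use the standard forward theory (see, for example, [2]). Under nonresonance, $P$ is an isomorphism from $H_0(\mathrm{curl})$ to its dual. Smooth data give solutions that are smooth up to the boundary.

### 7.1 The system is regular

Equations (19) imply $\mathrm d(q*E)=\mathrm d*H=0$. So $\mathrm d$ and $\mathrm d^*$ of $E,H$ are zeroth-order expressions in $(E,H)$, and their Hodge Laplacians are first-order expressions. Thus (19) defines a system with $m=6$.

The leading Taylor terms of a solution are closed and coclosed, so
$$\mathfrak g_k\subset\{(\mathrm d\phi,\mathrm d\psi):\phi,\psi\in\mathcal H_{k+1}\}. \tag{20}$$
To prove equality, rescale a ball of radius $h$ about the point to the unit ball. The right sides of (19) acquire a factor $h$.

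Work in a Hölder space of high noninteger order. For $b\in\{1,q\}$ there are operators $S_b$ on closed 2-forms, bounded uniformly in $h$, with
$$\mathrm dS_bF=F,\qquad\mathrm d(b*S_bF)=0. \tag{21}$$
To construct them, apply the Poincaré homotopy and correct by a gradient, solving a Dirichlet problem for $\operatorname{div}(b\nabla\cdot)$.

Let $\phi_h,\psi_h$ solve $\operatorname{div}(q\nabla\phi_h)=\Delta\psi_h=0$, with the boundary values of given harmonic polynomials $\phi,\psi$. In the space of pairs with $\mathrm d(q*E)=\mathrm d*H=0$, a Neumann series solves
$$E=\mathrm d\phi_h+hS_q(*H),\qquad H=\mathrm d\psi_h+hS_1(q*E).$$
These Maxwell fields converge to $(\mathrm d\phi,\mathrm d\psi)$. Rank is lower semicontinuous, and $\dim J^k=\sum_{l\le k}\dim\mathfrak g_l$. So equality holds in (20).

Hence $\mathfrak M$ is the sum of two copies of the ideal $(\xi_1,\xi_2,\xi_3)\subset\mathcal R$. It is torsion-free.

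### 7.2 Boundary determination

Use boundary normal coordinates $(x',x_3)$ for each $g_j$, with the same $x'$ on $\Gamma$. We show that $(g_j,q_j)$ have the same Taylor series at $x_3=0$.

For real $\xi\ne0$, consider formal boundary layers
$$e^{(ix'\cdot\xi-|\xi|_{g(x',0)}x_3)/h}\sum_{k\ge k_0}h^ka_k(x',x_3/h).$$
The $a_k$ are polynomial in the last variable and have a fixed small support in $x'$. On this class $\partial_3$ is invertible, and its inverse gains a factor $h$.

With $\tau=x_3/h$, the leading part of $\operatorname{div}(b\nabla\cdot)$ on amplitudes is $h^{-2}b(\partial_\tau^2-2|\xi|\partial_\tau)$. This is surjective on polynomials. So the scalar equation can be solved with a gain of $h^2$, and it has homogeneous solutions with any leading amplitude $\chi(x')$.

A closed 2-form $F$ has the primitive $\partial_3^{-1}F(\partial_3,\cdot)$. Correcting by a gradient gives operators (21) that gain a factor $h$. Iteration now gives formal solutions of (19) with leading term
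$$\chi(x')\,(i\xi,-|\xi|_g)\,e^{(ix'\cdot\xi-|\xi|_gx_3)/h}$$
in either one of $E,H$, the other field being smaller by a factor $h$. Truncate at high order and cut off in $x_3$. By well-posedness, the results differ from exact solutions with the same $\iota^*E$ by an arbitrarily high power of $h$.

Take such fields for medium 1 with $\xi$, and for medium 2 with $-\xi$. Let $\sigma_j=\sqrt{\det g_j}\,g_j^{-1}$. Stokes' theorem gives reciprocity, $\int f\wedge\Lambda f'=\int f'\wedge\Lambda f$. Applying Stokes' theorem to $E_1\wedge H_2-E_2\wedge H_1$ in the chart, and using $\Lambda_1^\Gamma=\Lambda_2^\Gamma$, we find that
$$\int(\sigma_1-\sigma_2)(H_1,H_2)+(q_1\sigma_1-q_2\sigma_2)(E_1,E_2)\,\mathrm dx$$
vanishes to arbitrarily high order in $h$.

Let $\gamma_j$ be $\sigma_j$ or $q_j\sigma_j$, according to which field leads, and let $k_j=|\xi|_{g_j}$. Since the amplitudes are arbitrary, the leading term gives
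$$(k_1+k_2)(\gamma_1^{33}k_1-\gamma_2^{33}k_2)=0 .$$
For $\gamma=\sigma$ this determines $(\det g)g^{\alpha\beta}$, $\alpha,\beta\le2$. That is the adjugate of the boundary metric, so it determines the metric. For $\gamma=q\sigma$ it then determines $q$.

Suppose both coefficients agree below order $l\ge1$. Write $\gamma_1-\gamma_2=x_3^l\dot\gamma+O(x_3^{l+1})$. The leading term now gives
$$\dot\gamma^{\alpha\beta}\xi_\alpha\xi_\beta+\dot\gamma^{33}|\xi|_g^2=0 .$$
For $\gamma=\sigma$, this says that the adjugates $\sigma_j^{33}\sigma_j^{\alpha\beta}$ agree at order $l$. So the metrics do. For $\gamma=q\sigma$ it then gives the same for $q$. This completes the induction.

### 7.3 A common cap

Attach $\Omega_0=\{-b(x')<x_3<0\}$, with its outer boundary, to both manifolds. Here $b\ge0$ is a small smooth bump, compactly supported in a chart of $\Gamma$ and positive exactly on a disc. By Section 7.2, the coefficients extend smoothly with common values on $\Omega_0$.

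Call the enlarged manifolds $\widetilde M_j$, and their interiors $X_j$. For small $b$ the operators $P_j$ remain invertible: after pullback to $M_j$, their forms are small perturbations of the original ones.

Let $f\in C_c^\infty(\Omega_0)$. The tangential trace of $P_1^{-1}f$ on $\partial M_1$ is supported in $\operatorname{supp}b\subset\Gamma$. Replace this solution on $M_1$ by the solution on $M_2$ with the same trace. The boundary maps agree, so the transmission conditions hold. Uniqueness gives
$$P_1^{-1}f=P_2^{-1}f\quad\text{on }\Omega_0. \tag{22}$$

The operator $P_j$ is symmetric for the bilinear pairing, and so is the kernel of its inverse. Apply $\mathcal J$ to this kernel in both variables to obtain $G_j$. It is a distribution of locally finite order that solves an elliptic system off the diagonal. Rescaled interior estimates give $|G_j|\le C|x-y|^{-a}$ locally.

Hypothesis 3 holds with $Q(E,H)=(P_1E,0)$, the density and fibre metric being absorbed into $Q$. It expresses the symmetry of $P_1$ and the identity $P_1^{-1}P_1(\chi E)=\chi E$.

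Fix a nonempty open $\Omega_1\Subset\Omega_0$. We need the following Runge property.

**(R)** *Any finite jets of local solutions at finitely many points of $X_j$ are realized by some $\mathcal JP_j^{-1}f$, with $f\in C_c^\infty(\Omega_1)$ vanishing near those points.*

Indeed, suppose a functional $\ell$ on these jets annihilates all such solutions. Then $x\mapsto\ell(G_j(x,\cdot))$ vanishes on $\Omega_1$ away from the points. By unique continuation it vanishes on $X_j$ away from the points. The representation formula in hypothesis 3 shows that $\ell$ annihilates all local solutions. This proves (R).

### 7.4 The local step

Suppose Theorem 4 applies to two Maxwell systems. Pull back the first medium by $\Psi$. Then $u_2=\Theta u_1$ for all pairs, and $*_2=c\,*_1$ on 1-forms, with $c>0$.

By (20), with equality, a solution vanishing at $y$ can have any two tracefree symmetric matrices as $\nabla E$ and $\nabla H$. Its image must again have symmetric derivatives. So, in orthonormal coordinates, each $3\times3$ block $B$ of $\Theta$ makes $BS$ symmetric for all tracefree symmetric $S$.

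Testing $S=\operatorname{diag}(1,-1,0)$ and its permutations shows that $B$ is diagonal. Off-diagonal $S$ then show that $B$ is scalar. Thus $\Theta$ is a $2\times2$ matrix of functions acting on $u=(E,H)^T$.

The equations read $\mathrm du_j=A_j*_1u_j$, where
$$A_1=\begin{pmatrix}0&1\\q_1&0\end{pmatrix},\qquad A_2=c\begin{pmatrix}0&1\\q_2&0\end{pmatrix}.$$
Hence $\mathrm d\Theta\wedge u=(A_2\Theta-\Theta A_1)*_1u$ for all values $u$.

If $\vartheta\wedge\alpha=z*\alpha$ for all covectors $\alpha$, wedging with $\alpha$ gives $z=0$, and then $\vartheta=0$. Applying this to each entry gives $\mathrm d\Theta=0$ and $A_2\Theta=\Theta A_1$. Since $\Theta=I$ on $W$, we get $c=1$ and $q_1=q_2$. Therefore $\Psi$ is an isometry that preserves $q$.

### 7.5 The global step

A *matching* is an orientation-preserving local isometry $\Phi$ from an open subset of $X_2$ to $X_1$ such that
$$\Phi^*q_1=q_2,\qquad\Phi^*P_1^{-1}f=P_2^{-1}f\quad\text{for all }f\in C_c^\infty(\Omega_1).$$
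By (R), for any two distinct points some source solution vanishes at the first and not at the second. So matchings are injective and agree on overlaps. By (22), the identity of $\Omega_0$ is a matching.

Let $\Phi$ be the union of all matchings, and $W$ the component of its domain containing $\Omega_0$. The kernels agree under $\Phi$ on $W\times\Omega_1$. By unique continuation they agree on $W\times W$ off the diagonal.

If $y_i\in W$ converges in $X_2$, then $\Phi(y_i)$ stays away from $\partial\widetilde M_1$. To see this, choose by (R) three source solutions whose wedge product is nonzero at the limit point. Matchings preserve the length of this product. On $\partial\widetilde M_1$ it vanishes, since all three fields are normal there.

Suppose $W\ne X_2$. Choose $y\in W$ very close to a frontier point. The largest geodesic ball about $y$ contained in $W$ has a boundary point $o\notin W$. On this ball,
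$$\Phi=\exp_{\Phi(y)}\circ\,\mathrm d\Phi_y\circ\exp_y^{-1}.$$
By the preceding paragraph, we can choose $y$ so that the radius is below both injectivity radii and both distances to the boundary. The formula then extends to a diffeomorphism beyond the closed ball. Neither $o$ nor its image lies in $\Omega_0$.

Pull back the first medium by this diffeomorphism. Sections 7.1 and 7.3 verify the hypotheses of Theorem 4 at $o$, with the ball as the known set. Section 7.4 extends $\Phi$ near $o$ as an isometry preserving $q$. By unique continuation the extension is a matching. This contradicts $o\notin W$.

Thus $W=X_2$. The same argument in the other direction, together with the separation of points, shows that $\Phi$ is onto $X_1$. It extends to the metric completions. The extension is smooth, because it preserves the distance to the boundary and the normal geodesics. It is the identity on $\Omega_0$, so it maps $M_2$ onto $M_1$ and fixes $\{b>0\}\subset\Gamma$.

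Let $E_j^f$ be the solution on $M_j$ with tangential trace $f\in C_c^\infty(\Gamma;T^*\Gamma)$. The difference $\Phi^*E_1^f-E_2^f$ has zero tangential electric and magnetic traces on $\{b>0\}$. Its extension by zero into $\Omega_0$ solves the equation, so it vanishes by unique continuation. Hence $\Phi^*f=f$ for every such $f$, which forces $\Phi|_\Gamma=\mathrm{id}$.

In the isotropic Euclidean case $\Phi$ is conformal, so it is a Möbius map by Liouville's theorem. It preserves orientation and fixes a piece of surface, so it is the identity. ∎

## 8. Proofs of Theorems 2 and 3

In both cases the manifold is known, and the two systems have the same principal metric. Section 7.3 applies to any symmetric second-order operator $P$ with invertible elliptic Dirichlet problem, provided the local boundary maps and the boundary jets on $\Gamma$ agree.

Let $W$ be the component containing $\Omega_0$ of the interior of the set where the coefficients agree. Source solutions and kernels agree on $W$ by unique continuation. If $W$ has an interior frontier, some coordinate ball in $W$ touches it at a point $o$.

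Once regularity is checked, Theorem 4 applies at $o$. The map $\Psi$ is conformal and is the identity on an open set. In dimension $n\ge3$, a conformal map on a connected set is determined by its 2-jet at a point, so $\Psi=\mathrm{id}$. It remains in each case to check the hypotheses and to deduce from $u_2=\Theta u_1$ that the coefficients agree near $o$.

### Elasticity

Nakamura and Uhlmann [20] showed that the full symbol of the displacement-to-traction map determines the boundary Taylor series of $\lambda,\mu$. The symbol is local, so the jets agree on $\Gamma$. The cap can be attached inside $\mathbb R^n$, and Korn's inequality gives invertibility.

Put $\theta=\operatorname{div}u$ and $\mathcal Ju=(u,\theta)$, as in [21]. With $e(u)$ the symmetric gradient, the equation is
$$Pu=\mu\Delta u+(\lambda+\mu)\nabla\theta+\theta\nabla\lambda+2e(u)\nabla\mu=0. \tag{23}$$
Take the divergence and eliminate $\Delta u$ by (23). This expresses $(\lambda+2\mu)\Delta\theta$ as a first-order expression in $(u,\theta)$. So we have a system, and
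$$\mathfrak g_k\subset\{v\in\mathcal H_k^n:\operatorname{div}v=0\}\oplus\mathcal H_k .$$

For constant coefficients equality holds. Each such $v$ is a solution. For $\pi\in\mathcal H_k$, the field $-\frac{\lambda+\mu}{2\mu}x\pi$ is a solution, and adding an element of $\mathcal H_{k+1}^n$ makes its divergence $\pi$.

For variable coefficients, solve Dirichlet problems on rescaled small balls. The solutions converge smoothly to any prescribed polynomial solution of the frozen equation. Semicontinuity of the rank of $u\mapsto j^k(u,\operatorname{div}u)$ gives equality again. Thus
$$\mathfrak M=(\mathcal R^n/\mathcal R\xi)\oplus\mathcal R .$$
Since $\xi_1,\xi_2$ is a regular sequence in $\mathcal R$, the map $v\mapsto\xi\wedge v$ embeds the first summand in a free module. So the system is regular.

Constant displacements are pairs. The relation given by Theorem 4 therefore has the form
$$u_2=u_1+b\,\theta_1,\qquad\theta_2=c\,\theta_1 ,$$
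with a vector field $b$ and a function $c$. Taking the divergence gives $b\cdot\nabla\theta_1=(c-1-\operatorname{div}b)\theta_1$. By the description of $\mathfrak g_0$ and $\mathfrak g_1$, the values $\nabla u_1$ and $\nabla\theta_1$ at a point are arbitrary. So $b=0$ and $u_1=u_2$.

Divide the two equations (23) by $\mu_j$ and subtract. The coefficient of $\nabla\theta$ gives $\lambda_1/\mu_1=\lambda_2/\mu_2$. Tracefree $e(u)$ give $\nabla\log(\mu_1/\mu_2)=0$. Since the parameters agree on $W$, they agree near $o$. This proves Theorem 2. ∎

### Products of solutions

Let $L=-\Delta_g+q$. Insert scalar boundary layers for $L$, constructed as in Section 7.2 with frequencies $\pm\xi$, into $\int Fuv=0$. If $F=x_n^lF_l+O(x_n^{l+1})$, the leading term gives $F_l=0$ on $\Gamma$. So $F$ vanishes there to infinite order.

Compare the symmetric operators
$$P_1=\begin{pmatrix}0&L\\L&0\end{pmatrix},\qquad P_2=\begin{pmatrix}F&L\\L&0\end{pmatrix},$$
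with $\mathcal J$ the identity. Both Dirichlet problems are invertible. Solutions $(u,v)$ with the same boundary data in $\Gamma$ differ by $(0,-L^{-1}(Fu))$. By Green's formula and the hypothesis, this difference has zero normal derivative on $\Gamma$. So the local boundary maps agree.

Rescaled Dirichlet problems give $\mathfrak g_k=\mathcal H_k^2$, so the first system is regular. Applying $\Delta_g$ to $u_2=\Theta u_1$ and comparing first-order terms gives $\nabla\Theta=0$, since 1-jets are arbitrary. Thus $\Theta=I$. Subtracting the equations gives $F=0$ near $o$. This proves Theorem 3. ∎
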